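\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[bookmarksnumbered=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{assumption}[definition]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\qf}{\mathrm{qf}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

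\begin{document}
\title{A derivation of BCS theory for the dilute Fermi gas\\ with a degenerate band minimum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider spin $1/2$ fermions in two and three dimensions whose kinetic energy is minimal on a sphere, as happens with spin--orbit coupling. They interact through a local pair potential $\lambda V$. At densities of order $\lambda\ll1$ the interaction is as large as the kinetic energy. We prove that the pressure in the thermodynamic limit is then given by the BCS (Hartree--Fock--Bogoliubov) variational principle, with a relative error $\cO(\lambda^{1/44})$, at zero and at positive temperature. For an attractive contact interaction we obtain the gap equation and the pairing transition, and we show that the true equilibrium states have off-diagonal order over distances much larger than the size of a pair. The same method proves the BCS formula for Gor'kov's Hamiltonian, without the reduction to pairs of zero momentum.
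\end{abstract}

\tableofcontents

\section{Introduction}
A basic problem of many-body quantum mechanics is to find the correlations which matter in the thermodynamic limit, and to justify the effective theory which describes them. In this paper we study fermions with spin $\sigma\in\{\up,\dn\}$ on the torus $\Lambda=\R^d/(L\mathbb Z)^d$, $d=2,3$, with Hamiltonian
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N h(-i\nabla_j)+\lambda\sum_{i<j}V(x_i-x_j).
\end{equation}

For $h(p)=|p|^2$, $d=3$ and a repulsive interaction with scattering length $a$, the low density regime is by now well understood. With equal spin densities, the ground state energy per volume is
\begin{equation}\label{eq:HY}
e(\rho)=\tfrac35(3\pi^2)^{2/3}\rho^{5/3}+2\pi a\rho^2+\tfrac{4}{35}(11-2\log2)(9\pi)^{2/3}a^2\rho^{7/3}+o(\rho^{7/3}).
\end{equation}
The second term was established in \cite{LSS}, and by Bogoliubov theory in \cite{FGHP}. Giacomelli \cite{Gia}, whose paper is our starting point, proved an upper bound with an error of the optimal order $\rho^{7/3}$. The full Huang--Yang formula was then proved in \cite{GHNS1,GHNS2}. See \cite{CWZ,HSS,BGLL} for positive temperature, two dimensions and the momentum distribution, and \cite{BNPSS,CHN,BLPS} for the correlation energy at high density. All these works expand around the free Fermi gas.

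The best known effect of correlations in a Fermi gas, Cooper pairing, is not visible in such an expansion. The theory of Bardeen, Cooper and Schrieffer \cite{BCS}, extended by Leggett to all densities \cite{Leg}, describes it by minimizing the free energy over quasi-free states. The resulting functional has been studied in depth \cite{BLS,HHSS,FHSS}. Its derivation from a Hamiltonian such as \eqref{eq:HN} is a long-standing open problem, see the review \cite{HS}. It is known to be exact for the reduced BCS Hamiltonian, where only pairs of zero total momentum interact and the interaction has infinite range \cite{Bog,BP}. It is also exact in Kac limits of interactions which move a pair over a long distance \cite{BPR}, and a dynamical version holds in a mean-field scaling \cite{MPS}. In these models the mean-field structure is part of the interaction. A local potential transfers arbitrary momenta and has no such structure.

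Here we derive BCS theory for \eqref{eq:HN}, with a local potential and in the thermodynamic limit, when $h$ attains its minimum on a sphere. The main examples are
\begin{equation}\label{eq:examples}
h(p)=(\boldsymbol\sigma\cdot p+1)^2,\qquad h(p)=\tfrac14(|p|^2-1)^2,
\end{equation}
where $\boldsymbol\sigma$ denotes the Pauli matrices. The first is the Laplacian with Rashba ($d=2$) or Weyl ($d=3$) spin--orbit coupling, and the second is a so-called moat band. Such gases are much studied in physics, see e.g.\ \cite{YS,CGM,VZS,BRK}. At density $\rho\ll1$ the particles fill a shell of width $\sim\rho$, so the kinetic energy per volume is of order $\rho^3$. The interaction energy is of order $\lambda\rho^2$. For $\rho\sim\lambda$ the two compete, and there is no expansion around the free gas. We show that the many-body problem nevertheless reduces to quasi-free states. For an attractive contact interaction we solve the resulting problem and prove that the equilibrium states are paired. To our knowledge this is the first derivation of BCS theory from a local two-body potential in dimension $d\ge2$ in the thermodynamic limit.

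The proof uses only that the relevant momenta lie in a thin shell. It therefore also covers the usual kinetic energy $|p|^2$ with an attraction acting in a shell around the Fermi surface, which is the textbook model of a superconductor \cite{Gor}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:main} contains the results and an outline of the proofs. In Section \ref{sec:HFB} we prove a priori bounds and remove the modes of high energy. Section \ref{sec:corr} controls the correlations among the remaining modes. The bound on the pressure follows in Section \ref{sec:upper}. In Section \ref{sec:BCS} we minimize the BCS functional, and in Section \ref{sec:order} we prove off-diagonal order. Two elementary estimates are in Appendix \ref{app}.

\section{Main results}\label{sec:main}
We work on the fermionic Fock space over $L^2(\Lambda;\C^2)$, with fields $\psi_\sigma(x)$ and number operator $\mathcal N$. The Hamiltonian is $\mathcal H=\mathbb H_0+\lambda\mathbb V$, where $\mathbb H_0=\dG(h(-i\nabla))$ and
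\[
\mathbb V=\frac12\sum_{\sigma,\sigma'}\int_\Lambda dx\int_{\R^d}V(dy)\,\psi^*_\sigma(x+y)\psi^*_{\sigma'}(x)\psi_{\sigma'}(x)\psi_\sigma(x+y).
\]

\begin{assumption}\label{asu}
The symbol $h(p)$ is a Hermitian $2\times2$ matrix depending continuously on $p$, and $V$ is real and even. For some $c_0>0$ one of the following holds.
\begin{itemize}
\item[(a)] $h(p)\ge c_0(|p|^2-1)^2$, and $V$ is a finite signed measure.
\item[(b)] $h(p)\ge c_0(|p|-1)^2$, $V$ is a bounded function of compact support, and $V-c_0|V|$ is stable: $\sum_{i<j}(V-c_0|V|)(x_i-x_j)\ge-Cn$ for all $x_1,\dots,x_n\in\R^d$.
\end{itemize}
\end{assumption}
Case (a) allows any integrable potential and the contact interaction $V=\pm\delta$. The Hamiltonian is defined as a quadratic form, see Lemma \ref{lem:high}. Case (b) covers the first example in \eqref{eq:examples} with the potentials of \cite{Gia}, and it allows attractive tails.

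For a state $\Gamma$ with von Neumann entropy $S(\Gamma)$ we set $\cF(\Gamma)=\langle\mathcal H-\mu\mathcal N\rangle_\Gamma-TS(\Gamma)$. The pressure and its BCS approximation are
\begin{equation}\label{eq:p}
p=-L^{-d}\inf_\Gamma\cF(\Gamma),\qquad p^{\qf}=-L^{-d}\inf_{\Gamma\text{ quasi-free}}\cF(\Gamma).
\end{equation}
Quasi-free states may contain pairing, and need not be translation invariant. An \emph{equilibrium state} is a minimizer of $\cF$, that is, the Gibbs state if $T>0$ and any ground state if $T=0$. We take
\[
\mu=\lambda^2\mu_0,\qquad T=\lambda^2T_0,\qquad \mu_0\in\R,\quad T_0\ge0 .
\]
The natural size of the pressure is then $\lambda^3$. Constants may depend on $h$, $V$ and on bounds for $|\mu_0|$ and $T_0$, but never on $\lambda$ or $L$.

\begin{theorem}[Validity of the BCS approximation]\label{thm:qf}
Under Assumption \ref{asu}, for $\lambda>0$ small enough and $L\ge L_0(\lambda)$,
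\[
0\le p-p^{\qf}\le C\lambda^{3+\frac1{44}} .
\]
\end{theorem}

For an attractive contact interaction the pressure can be computed.

\begin{assumption}\label{asu2}
Assumption \ref{asu}(a) holds, $h$ is smooth and $h(-i\nabla)$ commutes with time reversal. For $|p|$ near $1$, the lowest eigenvalue of $h(p)$ has constant multiplicity $m\in\{1,2\}$ and equals $e(|p|)$, with $e(1)=e'(1)=0$ and $e''(1)=2$. Finally, $\hat V(q)=-1$ for $|q|\le3$.
\end{assumption}
Examples are $V=-\delta$ together with $h=\frac14(|p|^2-1)^2$ or $h=\frac12(1+|p|^2)(\boldsymbol\sigma\cdot p+1)^2$. Set $\kappa=m|\mathbb S^{d-1}|/(2\pi)^d$ and
\[
F_T(x)=2T\log\Big(2\cosh\frac{\sqrt x}{2T}\Big),\qquad F_0(x)=\sqrt x .
\]
For $u\in\R$ and $\Delta\ge0$ define
\begin{equation}\label{eq:Phi}
\Phi(u,\Delta)=\frac\kappa2\int_\R\big[F_{T_0}(\xi^2+\Delta^2)-\xi\big]\,dt-u^2-\Delta^2,\qquad \xi=t^2-\mu_0-u .
\end{equation}

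\begin{theorem}[Gap equation]\label{thm:gap}
Under Assumption \ref{asu2}, $\Phi$ has a unique maximizer $(u_*,\Delta_*)$. For $\lambda$ small enough and $L\ge L_0(\lambda)$,
\[
p=\lambda^3\,\Phi(u_*,\Delta_*)+\cO(\lambda^{3+\frac1{44}}).
\]
If $\Delta_*>0$ then, with $\xi=t^2-\mu_0-u_*$ and $E=\sqrt{\xi^2+\Delta_*^2}$,
\begin{equation}\label{eq:gap}
\frac\kappa4\int_\R\frac{\tanh(E/2T_0)}{E}\,dt=1,\qquad
\frac\kappa2\int_\R\Big(1-\frac\xi E\tanh\frac E{2T_0}\Big)dt=2u_* .
\end{equation}
If $\mu_0>-(\pi\kappa/4)^2$, then $\Delta_*>0$ for $T_0=0$ and for small $T_0$, while $\Delta_*=0$ for large $T_0$.
\end{theorem}

These are the equations of the BCS--BEC crossover, with a Hartree shift $u_*$. The next result shows that $\Delta_*$ is a property of the equilibrium states themselves, with no symmetry breaking field. Let $B(x)=\psi_\dn(x)\psi_\up(x)$ and
\[
\mathbb O_R=\int_\Lambda dx\int_{\R^d}dy\;\frac{e^{-|y|^2/2R^2}}{(2\pi R^2)^{d/2}}\;B^*(x+y)B(x).
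\]

\begin{theorem}[Off-diagonal order]\label{thm:order}
Under Assumption \ref{asu2}, let $\lambda^{-1}\le R\le\lambda^{-1-\frac1{200}}$. For any equilibrium states,
\[
\lim_{\lambda\to0}\limsup_{L\to\infty}\left|\frac{\langle\mathbb O_R\rangle}{\lambda^2L^d}-\Delta_*^2\right|=0 .
\]
\end{theorem}
The size of a pair is $\lambda^{-1}$, and the distance between particles is $\lambda^{-1/d}$. In the paired phase, the pair correlation thus stays of the order of the squared density over distances much larger than both.

Our last result concerns Gor'kov's Hamiltonian \cite{Gor}. Let $\psi^w_\sigma$ be the fields projected on the shell $\big||p|^2-1\big|\le w$, so that $w$ is the ratio of the Debye energy to the Fermi energy. Let $n_\sigma=\psi^{w*}_\sigma\psi^w_\sigma$, and let $2\rho_0L^d$ be the number of momenta in the shell. Put
\[
\mathcal H_g=\dG(|p|^2-1)-g\int_\Lambda(n_\up(x)-\rho_0)(n_\dn(x)-\rho_0)\,dx .
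\]
We write $p_g$ for its pressure at temperature $wT_0$, and $\nu=|\mathbb S^{d-1}|/(2(2\pi)^d)$ for the density of states.

\begin{theorem}[Gor'kov's Hamiltonian]\label{thm:gorkov}
Fix $g_0>0$. For $0<g\le g_0$, $w$ small enough and $L\ge L_0(w)$,
\[
p_g-p_0=w^2\max_{\Delta\ge0}\Big\{\nu\int_{-1}^1\big[F_{T_0}(s^2+\Delta^2)-F_{T_0}(s^2)\big]ds-\frac{\Delta^2}g\Big\}+\cO(w^{2+\frac16}).
\]
At $T_0=0$ the maximizer is $\Delta=1/\sinh(1/\nu g)$, and $p_g-p_0=2\nu w^2/(e^{2/\nu g}-1)+\cO(w^{2+1/6})$.
\end{theorem}
This is the condensation energy of \cite{BCS}. The error is uniform in $g$, so the exponentially small main term is resolved whenever $1/\nu g\le\frac1{13}|\log w|$.

\begin{remark}[What is not proved]
Theorem \ref{thm:order} gives order over a large but finite distance. It does not give long-range order at fixed $\lambda$. We also do not treat $h(p)=|p|^2$ with a local potential, where the gap is exponentially small in the coupling. The exponents in the error terms are not expected to be optimal.
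\end{remark}

\subsection{Strategy of the proofs}
The inequality $p\ge p^{\qf}$ is trivial. For the converse we first remove the modes outside a shell of width $w$, slightly larger than $\lambda$.

In a thin shell the interaction should matter only if two of its four momenta almost cancel. This can happen in three ways, which give the direct, exchange and pairing terms. The picture is familiar from the perturbative renormalization group \cite{FMRT,Sha}. We prove it as an operator inequality: the rest of the interaction, which in $d=3$ contains almost all of its terms, is small \emph{in norm} (Proposition \ref{pro:fast}). The proof bounds the square of a cubic operator by an anticommutator. This device has been used for other purposes in \cite{Bach,CHN,Chr,HO}.

The three remaining terms are products of quadratic operators with small momentum, and there are far fewer of these than there are modes. We couple each of them to a weak random source, which makes their variances small at a negligible cost in free energy. This is a version of the approximating Hamiltonian method \cite{Bog} with an extensive number of sources, randomized as in the theory of spin glasses. The perturbed Gibbs state can then be replaced by a quasi-free state.

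To minimize over quasi-free states we use concavity in the square of the Bogoliubov--de Gennes operator, an idea of Bach, Lieb and Solovej \cite{BLS}. We keep the remainder terms, and they give Theorem \ref{thm:order}.

\section{The Hartree--Fock--Bogoliubov approximation}\label{sec:HFB}
\subsection{Quasi-free states and quartic operators}
All states below are even, that is, they commute with $(-1)^{\mathcal N}$; this does not change \eqref{eq:p}. For an even state $\Gamma$ there is a unique quasi-free state $\Gamma^{\qf}$ with the same expectations of all quadratic operators, and $S(\Gamma^{\qf})\ge S(\Gamma)$. We refer to \cite{BLS} for these facts and for Wick's rule.

A \emph{quartic operator} is a symmetric operator of the form
\[
\sum_{\sigma_1,\dots,\sigma_4}\int \mathfrak m_\sigma(dy)\int_\Lambda dx\,\psi^*_{\sigma_1}(x+y_1)\psi^*_{\sigma_2}(x+y_2)\psi_{\sigma_3}(x+y_3)\psi_{\sigma_4}(x+y_4),
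\]
where the $\mathfrak m_\sigma$ are complex measures whose total variation is bounded by a constant. Both $\mathbb V$ and $\mathbb O_R$ are of this form. \emph{In case (a), Sections \ref{sec:HFB}--\ref{sec:upper} apply with any quartic operator in place of $\mathbb V$.}

Let $P_w=\one(h\le w^2)$, and let $\mathbb V_w$ be $\mathbb V$ with all fields projected by $P_w$. A field projected by $P_w$ has squared norm at most $n(w):=L^{-d}\operatorname{rank}P_w$. For $L\ge L_0(\lambda)$,
\begin{equation}\label{eq:count}
n(w)\le Cw\quad\text{if }\lambda\le w\le1,\qquad n(w)\le Cw^{3/2}\quad\text{if }w\ge1\text{ in case (a)}.
\end{equation}
In case (b) we have $n(w)\le Cw^3$ for $w\ge1$.

\subsection{Removing the modes of high energy}
\begin{lemma}\label{lem:high}
Let $\lambda\le w\le\frac12$. For a state $\Gamma$ put $\theta=L^{-d}\langle\mathbb H_0\rangle$ and $A=\min\{w,\lambda+(\theta/\lambda)^{1/2}\}$. Then $|\langle\mathbb V_w\rangle|\le CA^2L^d$ and
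\begin{equation}\label{eq:high}
L^{-d}\langle\mathbb V-\mathbb V_w\rangle\ge-C\big(A(\theta/w)^{1/2}+\theta/w+w\,\theta^{1/2}\big).
\end{equation}
In case (a) the same bound holds for $-\mathbb V$.
\end{lemma}
\begin{proof}
Let $\Psi=\Gamma^{1/2}$, viewed as a vector in the Hilbert--Schmidt space. Split
\[
\psi_\sigma(x+y)\psi_{\sigma'}(x)\Psi=\mathsf a+\mathsf b+\mathsf c .
\]
In $\mathsf a$ both fields are projected by $P_w$, in $\mathsf c$ both are projected by $1-P_1$, and $\mathsf b$ is the rest. We use the norm $\|\mathsf f\|^2=\sup_y\sum_{\sigma,\sigma'}L^{-d}\int\|\mathsf f(x,y)\|_{\HS}^2dx$.

Let $w_j=2^jw$. Consider the terms in which one field lies in $w_j^2<h\le w_{j+1}^2$ and the other in $h\le w_{j+1}^2$. We anticommute the first field to the right and bound the second in norm. These terms then have norm at most $C(n(w_{j+1})\theta/w_j^2)^{1/2}$. The terms with exactly one field in $h>1$ have norm at most $C\theta^{1/2}$. Summing with \eqref{eq:count}, we obtain
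\[
\|\mathsf b\|\le C(\theta/w)^{1/2},\qquad \|\mathsf c\|\le C\theta^{1/2}\quad\text{in case (a)}.
\]
Clearly $\|\mathsf a\|\le Cw$. The same dyadic sum, started at $\lambda$, gives $\|\mathsf a\|\le C(\lambda+(\theta/\lambda)^{1/2})$. In case (a) all claims now follow from the Cauchy--Schwarz inequality.

In case (b) the terms containing $\mathsf c$ need a separate argument. Write $(\mathsf f,\mathsf g)_V=\sum_{\sigma,\sigma'}L^{-d}\iint V(y)\langle\mathsf f,\mathsf g\rangle\,dx\,dy$. Stability passes to the torus, by applying it to periodic configurations. Applied to the particles with $h>1$, whose number is at most $\mathbb H_0$, it gives $(\mathsf c,\mathsf c)_V\ge c_0(\mathsf c,\mathsf c)_{|V|}-C\theta$. Hence
\[
(\mathsf c,\mathsf c)_V+2\operatorname{Re}(\mathsf c,\mathsf b)_V\ge-C\theta-C\|\mathsf b\|^2 .
\]
In $(\mathsf c,\mathsf a)_V$ we integrate over $y$ first. This produces the operator $\dG((1-P_1)V(\cdot-x)P_w)$, whose norm is at most $\|V(\cdot-x)P_w\|_{\tr}\le Cw^{1/2}$ by Lemma \ref{lem:trace}. The two remaining fields contribute $\theta^{1/2}$ and $Cw^{1/2}$. Thus $|(\mathsf c,\mathsf a)_V|\le Cw\theta^{1/2}$.
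\end{proof}

From now on, in Theorems \ref{thm:qf}--\ref{thm:order},
\begin{equation}\label{eq:w}
w=Z\lambda,\qquad Z=\lambda^{-1/22}.
\end{equation}
We denote by $p_w$ and $p_w^{\qf}$ the quantities \eqref{eq:p} with the states restricted to the Fock space over $\operatorname{Ran}P_w$.

\begin{proposition}[A priori bounds]\label{pro:apriori}
Every state with $\cF(\Gamma)\le0$ satisfies $\langle\mathbb H_0\rangle\le C\lambda^3L^d$. Moreover $p\le p_w+C\lambda^{3+1/44}$.
\end{proposition}
\begin{proof}
Use Lemma \ref{lem:high} with $M\lambda$ in place of $w$, for a large constant $M$. It gives
\[
\lambda L^{-d}\langle\mathbb V\rangle\ge-C(M^2\lambda^3+\theta/M)\ge-\theta/4-C\lambda^3 .
\]
By \eqref{eq:count}, the free gas with Hamiltonian $\frac12\mathbb H_0$ has pressure at most $C\lambda^3$. So $L^{-d}\cF(\Gamma)\ge\theta/4-C\lambda^3$, which proves the first claim.

The vacuum has $\cF=0$, so the first claim applies to an equilibrium state. For it, \eqref{eq:high} with \eqref{eq:w} gives
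\[
\lambda L^{-d}\langle\mathbb V-\mathbb V_w\rangle\ge-C\lambda^3\big(Z^{-1/2}+Z\lambda^{1/2}\big)\ge-C\lambda^{3+1/44}.
\]
By subadditivity of the entropy, $p$ is at most $p_w+C\lambda^{3+1/44}$ plus the free pressure of the modes with $h>w^2$. The latter is $\cO(\lambda^3e^{-cZ^2})$.
\end{proof}

\section{The correlation structure}\label{sec:corr}
In this section $w$ is any small number. For each $k\in(2\pi/L)\mathbb Z^d$ we are given a projection $P_k$ on $\C^2$, which vanishes unless $\big||k|-1\big|\le Cw$. Let $\fh=\bigoplus_k\operatorname{Ran}P_k$. On the Fock space over $\fh$ we consider
\begin{equation}\label{eq:shellH}
H=\dG(\xi)+gW,\qquad g\ge0,\qquad \|\xi\|+gw+T\le E .
\end{equation}
Here $\xi$ is self-adjoint on $\fh$, and $W$ is a quartic operator with its fields projected on $\fh$. Define $p_\fh$ and $p_\fh^{\qf}$ by \eqref{eq:p}, with $\cF=\langle H\rangle-TS$.

\begin{theorem}[Fermions in a thin shell]\label{thm:shell}
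For $w$ small enough and $L\ge L_0(w)$, we have $0\le p_\fh-p_\fh^{\qf}\le CEw^{7/6}$.
\end{theorem}

\subsection{Decomposition of the interaction}
Choose a basis of $\fh$ consisting of plane waves. Let $c_\alpha$ run through the corresponding creation and annihilation operators, and let $k_\alpha$ be the momentum which $c_\alpha$ adds to a state. There are $n\le CwL^d$ indices, at most four for each momentum. We have $\{c_\alpha^*,c_\beta\}=\delta_{\alpha\beta}$, and $\{c_\alpha,c_\beta\}=0$ unless $k_\alpha+k_\beta=0$.

A \emph{field} is an operator $\phi(x)=L^{-d/2}\sum_\alpha f(\alpha)e^{-ik_\alpha\cdot x}c_\alpha$ with $|f|\le1$. It satisfies $\|\phi(x)\|^2\le Cw$. A \emph{monomial} is
\begin{equation}\label{eq:mono}
\int_\Lambda\phi_1\phi_2\phi_3\phi_4\,dx=L^{-d}\sum_{k_1+\dots+k_4=0}f_1(\alpha_1)\cdots f_4(\alpha_4)\,c_{\alpha_1}c_{\alpha_2}c_{\alpha_3}c_{\alpha_4},\qquad k_i=k_{\alpha_i}.
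\end{equation}
A \emph{superposition} is an integral against a complex measure of total variation at most $C$. The operator $W$ is a superposition of monomials.

Fix $\eta\in C_c^\infty(\R^d)$, equal to $1$ for $|q|\le1$ and to $0$ for $|q|\ge2$. Put
\[
Q=w^{2/3},\qquad \eta_j=\eta\big((k_1+k_j)/Q\big),\quad j=2,3,4 .
\]
By Fourier's formula, $\eta_j$ is a superposition of the phases $e^{iy\cdot k_1}e^{iy\cdot k_j}$, which can be absorbed in $f_1$ and $f_j$. So multiplying the coefficients in \eqref{eq:mono} by $\eta_j$ gives a superposition of monomials. We insert
\[
1=\eta_2+(1-\eta_2)\eta_3+(1-\eta_2)(1-\eta_3)\eta_4+(1-\eta_2)(1-\eta_3)(1-\eta_4)
\]
and obtain $W=W_2+W_3+W_4+W_{\rm fast}$. Here $W_j$ is a superposition of monomials multiplied by $\eta_j$. The operator $W_{\rm fast}$ is a superposition of monomials, and its total coefficient vanishes unless $|k_i+k_j|>Q$ for all $i\ne j$.

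\subsection{The fast part}
\begin{lemma}\label{lem:cliff}
Let $A_{\alpha_1\alpha_2\alpha_3\alpha_4}$ be totally antisymmetric, and $B_{\alpha\beta}=\sum_{\gamma,\delta}A_{\alpha\beta\gamma\delta}c_\gamma c_\delta$. Then
\[
\Big\|\sum A_{\alpha_1\alpha_2\alpha_3\alpha_4}c_{\alpha_1}c_{\alpha_2}c_{\alpha_3}c_{\alpha_4}\Big\|^2\le Cn\,\Big\|\sum_{\alpha,\beta}\{B_{\alpha\beta}^*,B_{\alpha\beta}\}\Big\| .
\]
\end{lemma}
\begin{proof}
The statement is invariant under unitary changes of basis. We may thus replace the $c_\alpha$ by self-adjoint $\gamma_a$ with $\{\gamma_a,\gamma_b\}=2\delta_{ab}$. For a set $I$ of three indices let $\gamma_I$ be the ordered product. For $\mathsf T=\sum_{|I|=3}t_I\gamma_I$ put $\partial_b\mathsf T=\frac12\{\gamma_b,\mathsf T\}$. We claim that
\begin{equation}\label{eq:anti}
\{\mathsf T^*,\mathsf T\}=\sum_b\{(\partial_b\mathsf T)^*,\partial_b\mathsf T\}-4\sum_I|t_I|^2 .
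\end{equation}
Both sides are sesquilinear, so it is enough to compare them on a pair $\gamma_I,\gamma_J$. If $|I\cap J|$ is $0$ or $2$, all anticommutators vanish. If $I\cap J=\{b\}$, write $\gamma_I=\gamma_bX$ and $\gamma_J=\gamma_bY$; both sides equal $\{X^*,Y\}$. If $I=J$, the identity reads $2=6-4$.

The operator in the lemma is $\sum_a\gamma_a\mathsf T_a$, where $\mathsf T_a=\sum A_{abcd}\gamma_b\gamma_c\gamma_d$ and $\partial_b\mathsf T_a=3B_{ab}$. By Cauchy--Schwarz and \eqref{eq:anti},
\[
\Big\|\sum_a\gamma_a\mathsf T_a\Psi\Big\|^2\le n\sum_a\langle\Psi,\{\mathsf T_a^*,\mathsf T_a\}\Psi\rangle\le9n\sum_{a,b}\langle\Psi,\{B_{ab}^*,B_{ab}\}\Psi\rangle.\qedhere
\]
\end{proof}

\begin{proposition}\label{pro:fast}
We have $\|W_{\rm fast}\|\le Cw^{13/6}L^d$.
\end{proposition}
\begin{proof}
The four operators in each term of $W_{\rm fast}$ anticommute, since no two momenta add up to zero. We may therefore antisymmetrize the coefficient. It is still a superposition of coefficients of the form \eqref{eq:mono}, and it still vanishes for $|k_1+k_2|\le Q$. Hence the family $(B_{\alpha_1\alpha_2})$ of Lemma \ref{lem:cliff} is a superposition of the families
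\[
\tilde B_{\alpha_1\alpha_2}=\one(|k_1+k_2|>Q)\,f_1(\alpha_1)f_2(\alpha_2)\,L^{-d}D_{-k_1-k_2},\qquad D_q=\sum_{k_3+k_4=q}f_3(\alpha_3)f_4(\alpha_4)c_{\alpha_3}c_{\alpha_4}.
\]
By Lemma \ref{lem:shells}, for $|q|>Q$ there are at most $Cw^{4/3}L^d$ pairs $(\alpha_1,\alpha_2)$ with $k_1+k_2=q$. For a unit vector $\Psi$, Plancherel's identity gives
\[
\sum_{\alpha_1,\alpha_2}\|\tilde B_{\alpha_1\alpha_2}\Psi\|^2\le Cw^{4/3}L^{-d}\sum_q\|D_q\Psi\|^2=Cw^{4/3}\int_\Lambda\|\phi_3(x)\phi_4(x)\Psi\|^2dx\le Cw^{10/3}L^d .
\]
The same holds for the adjoints. By the triangle inequality it also holds for $B_{\alpha_1\alpha_2}$. Lemma \ref{lem:cliff} yields $\|W_{\rm fast}\|^2\le CwL^d\cdot w^{10/3}L^d$.
\end{proof}

\subsection{The slow part}
For an even state $\Gamma$ write $\delta_\Gamma(X)=\langle X\rangle_\Gamma-\langle X\rangle_{\Gamma^{\qf}}$.

\begin{proposition}\label{pro:slow}
There are finitely many self-adjoint operators $X_i=\sum x^i_{\alpha\beta}c_\alpha c_\beta$ and weights $a_i>0$, with
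\begin{equation}\label{eq:Xi}
\|x^i\|\le CL^{-d/2},\qquad\|x^i\|_{\HS}^2\le Cw,\qquad\sum_ia_i\le CQ^dL^d,
\end{equation}
such that every even state satisfies
\begin{equation}\label{eq:slow}
|\delta_\Gamma(W)|\le\sum_ia_i\Var_\Gamma(X_i)+Cw^{13/6}L^d .
\end{equation}
\end{proposition}
\begin{proof}
Proposition \ref{pro:fast} takes care of $W_{\rm fast}$. Since $\delta_\Gamma$ vanishes on operators of degree at most two, $\delta_\Gamma(c_{\alpha_1}c_{\alpha_2}c_{\alpha_3}c_{\alpha_4})$ is totally antisymmetric. So $W_3$ and $W_4$ can be treated like $W_2$. The space of operators is finite dimensional, and by Carath\'eodory's theorem we may take all superpositions to be finite sums.

Consider one monomial multiplied by $\eta_2$. It equals $\sum_q\eta(q/Q)A_qA'_{-q}$, where
\[
A_q=L^{-d/2}\sum_{k_1+k_2=q}f_1(\alpha_1)f_2(\alpha_2)c_{\alpha_1}c_{\alpha_2},
\]
and $A'_q$ is defined likewise with $f_3,f_4$. The real and imaginary parts of these operators satisfy the first two bounds in \eqref{eq:Xi}, and there are at most $CQ^dL^d$ values of $q$. By Wick's rule,
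\[
\delta_\Gamma(A_qA'_{-q})=\langle A_qA'_{-q}\rangle-\langle A_q\rangle\langle A'_{-q}\rangle-(\text{two cross pairings}).
\]
The covariance is bounded by the variances of the real and imaginary parts. A cross pairing is bounded by
\[
L^{-d}\sum_{k_1+k_2=q}\ \sum_{k_3+k_4=-q}|\langle c_{\alpha_1}c_{\alpha_3}\rangle|\,|\langle c_{\alpha_2}c_{\alpha_4}\rangle|\le CL^{-d}\sum_{\alpha,\beta}|\langle c_\alpha c_\beta\rangle|^2\le Cw,
\]
because the matrix $\langle c_\alpha c_\beta\rangle$ has norm at most one. The sum of the cross pairings over $q$ is thus at most $CQ^dwL^d\le Cw^{7/3}L^d$. Here we used $d\ge2$.
\end{proof}

\subsection{Random sources}
\begin{proof}[Proof of Theorem \ref{thm:shell}]
At fixed $L$ both pressures are continuous in $T$, so we may assume $T>0$. Let $y_i$ be independent standard Gaussian variables, and put
\[
Y=s\sum_i\sqrt{a_i}\,y_iX_i,\qquad s=Ew^{1/6}Q^{-d/2}.
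\]
Let $\Gamma_y$ be the Gibbs state of $H-Y$. It is even.

\smallskip
\noindent\emph{Size of the perturbation.} Write an operator $G$ as a sum of products of at most four linear forms $\sum_\alpha z_\alpha c_\alpha$. Let $\tn G$ be the infimum, over such representations, of the sum of the products of the norms $\|z\|_2$. Then $\|G\|\le4\tn G$. For a quadratic operator, $\tn G$ is at most the trace norm of its matrix, by the singular value decomposition. Hence $\tn H\le CEwL^d$ by \eqref{eq:shellH}. By \eqref{eq:Xi},
\begin{equation}\label{eq:Y}
\E\tn Y\le\sqrt n\;s\Big(\sum_ia_i\|x^i\|_{\HS}^2\Big)^{1/2}\le CEw^{7/6}L^d .
\end{equation}
The commutator with $X_i$ maps linear forms to linear forms, with norm at most $C\|x^i\|$. By the Leibniz rule,
\begin{equation}\label{eq:double}
\E\big\|[X_i,[H-Y,X_i]]\big\|\le CL^{-d}\big(\tn H+\E\tn Y\big)\le CEw .
\end{equation}

\noindent\emph{The variances.} Let $\chi_i\ge0$ be the derivative of $\langle X_i\rangle_{\Gamma_y}$ with respect to the coefficient of $X_i$ in $Y$. Gaussian integration by parts gives $\E\langle Y\rangle_{\Gamma_y}=s^2\sum_ia_i\E\chi_i$. By \eqref{eq:Y},
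\begin{equation}\label{eq:chi}
\sum_ia_i\E\chi_i\le CE^{-1}w^{5/6}Q^dL^d .
\end{equation}
We use the standard inequality (see \cite{DLS})
\[
\Var_{\Gamma_y}(X_i)\le T\chi_i+\tfrac12\Big(\chi_i\,\big\langle[X_i,[H-Y,X_i]]\big\rangle_{\Gamma_y}\Big)^{1/2}.
\]
To see it, note that $\chi_i$, the variance and the double commutator are the integrals of $1$, $\frac\omega2\coth\frac\omega{2T}$ and $\omega^2$ against the same positive spectral measure, and that $\frac\omega2\coth\frac\omega{2T}\le T+\frac12|\omega|$. From \eqref{eq:double}, \eqref{eq:chi} and Cauchy--Schwarz we get
\[
\sum_ia_i\E\Var_{\Gamma_y}(X_i)\le C\big(w^{5/6}+w^{11/12}\big)Q^dL^d\le Cw^{13/6}L^d .
\]
Thus $g\,\E|\delta_{\Gamma_y}(W)|\le CEw^{7/6}L^d$, by \eqref{eq:slow} and $g\le E/w$.

\smallskip
\noindent\emph{Conclusion.} Since $\Gamma_y$ minimizes $\cF-\langle Y\rangle$, and $S(\Gamma_y^{\qf})\ge S(\Gamma_y)$,
\[
\inf\cF\ge\cF(\Gamma_y)-2\|Y\|\ge\cF(\Gamma_y^{\qf})-g|\delta_{\Gamma_y}(W)|-2\|Y\| .
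\]
We bound $\cF(\Gamma_y^{\qf})\ge-L^dp_\fh^{\qf}$ and take the expectation.
\end{proof}

\section{An upper bound on the pressure}\label{sec:upper}
\begin{proof}[Proof of Theorem \ref{thm:qf}]
Take $w$ as in \eqref{eq:w}. We apply Theorem \ref{thm:shell} with $\fh=\operatorname{Ran}P_w$, $\xi=h-\mu$, $g=\lambda$ and $E=Cw^2$. It gives $p_w\le p_w^{\qf}+Cw^{19/6}$, and $w^{19/6}=\lambda^{3+1/44}$. A quasi-free state over $\fh$, extended by the vacuum, is a quasi-free state on the full Fock space. With Proposition \ref{pro:apriori} we conclude that
\begin{equation}\label{eq:chain}
p_w^{\qf}\le p^{\qf}\le p\le p_w^{\qf}+C\lambda^{3+1/44}.\qedhere
\end{equation}
\end{proof}

\section{Minimization of the BCS functional}\label{sec:BCS}
\subsection{An inequality for quasi-free states}
We return to \eqref{eq:shellH} with $g>0$ and $W=-\int\psi_\up^*\psi_\dn^*\psi_\dn\psi_\up\,dx$. Assume that $\fh$ and $\xi$ are invariant under time reversal, that each nonzero $P_k$ has rank $m$, and that $\xi$ is a scalar $\xi_k$ on $\operatorname{Ran}P_k$. Define
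\[
\Phi_\fh(u,\Delta)=\frac1{2L^d}\tr_\fh\Big[F_T\big((\xi-u)^2+\Delta^2\big)-(\xi-u)\Big]-\frac{u^2+\Delta^2}g .
\]
For a quasi-free state $\Gamma$ with density $\rho(x)$ put
\[
u(x)=\frac g2\rho(x)=\bar u+v(x),\qquad\Delta(x)=g\langle\psi_\dn(x)\psi_\up(x)\rangle ,
\]
where $\bar u$ is the mean of $u$. We use Fourier coefficients $v(x)=\sum_qv_qe^{iq\cdot x}$, and $L^r$ norms with respect to $L^{-d}dx$. Set
\[
D^2=\|v\|_2^2+\|\Delta\|_2^2,\qquad E_k=\sqrt{(\xi_k-\bar u)^2+D^2},\qquad K_k=\frac{E_k}{\tanh(E_k/2T)},
\]
and $K_k=\infty$ if $P_k=0$.

We use the Nambu spinor $(\psi_\up,\psi_\dn,\psi_\dn^*,-\psi_\up^*)$. Let $G$ be the corresponding generalized density matrix on $\fh\oplus\fh$. Its upper left block is the one-particle density matrix $\gamma$, and $0\le G\le1$. Put $M=1-2G$. Finally, let
\[
\mathbb B=\begin{pmatrix}\xi-u&-\Delta\\-\overline\Delta&-(\xi-u)\end{pmatrix},
\]
projected on $\fh\oplus\fh$. The blocks of $M$ and $\mathbb B$ in momentum space are denoted by $M_{kk'}$ and $\mathbb B_{kk'}$.

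\begin{proposition}\label{pro:BCS}
We have $p_\fh^{\qf}=\max\Phi_\fh$. If $D>0$ or $T>0$, then
\begin{equation}\label{eq:sos}
\frac{\cF(\Gamma)}{L^d}\ge-\Phi_\fh(\bar u,D)+\sum_{k,k'}\frac{K_k+K_{k'}}{16L^d}\Big\|M_{kk'}-\frac{2\,\mathbb B_{kk'}}{K_k+K_{k'}}\Big\|_{\HS}^2+\sum_q\omega(q)\big(|v_q|^2+|\Delta_q|^2\big),
\end{equation}
where the double sum runs over the shell and
\begin{equation}\label{eq:omega}
\omega(q)=\frac m{2L^d}\sum_k\Big(\frac1{4K_k}+\frac1{4K_{k+q}}-\frac1{K_k+K_{k+q}}\Big).
\end{equation}
Every term in \eqref{eq:omega} is nonnegative. In all cases $L^{-d}\cF(\Gamma)\ge-\Phi_\fh(\bar u,D)$.
\end{proposition}
\begin{proof}
By Wick's rule,
\begin{equation}\label{eq:wick}
\langle\psi_\up^*\psi_\dn^*\psi_\dn\psi_\up\rangle=\rho_\up\rho_\dn-|\langle\psi_\up^*\psi_\dn\rangle|^2+|\langle\psi_\dn\psi_\up\rangle|^2\le\tfrac14\rho^2+|\langle\psi_\dn\psi_\up\rangle|^2,
\end{equation}
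with equality for states invariant under time reversal. Consider the quadratic Hamiltonian
\[
H_{u,\Delta}=\dG(\xi-u)-\int_\Lambda\big(\Delta\,\psi_\up^*\psi_\dn^*+\text{h.c.}\big)dx .
\]
By \eqref{eq:wick} and the definition of $u$ and $\Delta$,
\begin{equation}\label{eq:lin}
\langle H\rangle\ge\langle H_{u,\Delta}\rangle+\frac{L^d}g(\bar u^2+D^2),\qquad\langle H_{u,\Delta}\rangle=\frac12\tr_\fh(\xi-\bar u)-\frac14\tr\mathbb BM .
\end{equation}
Also $S(\Gamma)=\frac12\tr\mathsf s(M)$, where $\mathsf s(x)$ is the entropy of the probability vector $(\frac{1-x}2,\frac{1+x}2)$.

The function $-\mathsf s(x)$ is convex in $x^2$, since its power series has positive coefficients apart from the constant. Its tangent at $x=\tanh(E/2T)$ gives
\[
-T\mathsf s(x)\ge\frac K4x^2+\frac{E^2}{4K}-\frac12F_T(E^2),\qquad K=\frac E{\tanh(E/2T)},\quad|x|\le1 .
\]
This is also true for $T=0$. We sum it over eigenbases of $M$ and of the operator $E$, weighted by the squared overlaps. On $\fh\oplus\fh$ we obtain
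\[
-TS(\Gamma)\ge\frac18\tr KM^2+\frac18\tr\frac{E^2}K-\frac14\tr F_T(E^2).
\]
Now $\tr KM^2=\frac12\sum(K_k+K_{k'})\|M_{kk'}\|_{\HS}^2$. We complete the square with the term $-\frac14\tr\mathbb BM$ of \eqref{eq:lin}. This gives the first two terms on the right of \eqref{eq:sos}, together with $L^{-d}$ times
\[
\frac18\tr\frac{E^2}K-\frac14\sum_{k,k'}\frac{\|\mathbb B_{kk'}\|_{\HS}^2}{K_k+K_{k'}} .
\]
Since $v_0=0$, we have
\[
\|\mathbb B_{k+q,k}\|_{\HS}^2\le m\big(2(\xi_k-\bar u)^2\delta_{q,0}+2|v_q|^2+|\Delta_q|^2+|\Delta_{-q}|^2\big).
\]
The terms with $(\xi_k-\bar u)^2$ cancel. The others give the last term of \eqref{eq:sos}, because $D^2=\sum_q(|v_q|^2+|\Delta_q|^2)$. The terms in \eqref{eq:omega} have the form
\begin{equation}\label{eq:sq}
\frac{(K-K')^2}{4KK'(K+K')}\ge0 .
\end{equation}
The last claim of the proposition, for $D=T=0$, follows by letting $T\to0$. So $p_\fh^{\qf}\le\max\Phi_\fh$.

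Conversely, let $u$ and $\Delta$ be any real constants, and take the Gibbs state of $H_{u,\Delta}$ (or its limit as $T\to0$). It is invariant under time reversal, so \eqref{eq:wick} is an equality. Hence $\langle H\rangle\le\langle H_{u,\Delta}\rangle+L^d(u^2+\Delta^2)/g$, by completing the square. Diagonalizing $H_{u,\Delta}$ gives $L^{-d}\cF\le-\Phi_\fh(u,\Delta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
Under Assumption \ref{asu2}, $\mathbb V_w$ equals the operator $W$ above, because all momentum transfers in the shell are at most $3$. Take $\fh=\operatorname{Ran}P_w$ and $g=\lambda$. We let $L\to\infty$ and substitute $t=\operatorname{sgn}(|k|-1)\sqrt{e(|k|)}/\lambda$. This gives
\begin{equation}\label{eq:PhiZ}
\lambda^{-3}\Phi_\fh(\lambda^2u,\lambda^2\Delta)\longrightarrow\frac\kappa2\int_{-Z}^Z\big(1+\cO(\lambda|t|)\big)\big[F_{T_0}(\xi^2+\Delta^2)-\xi\big]dt-u^2-\Delta^2 .
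\end{equation}
The bracket is nonnegative. It is at most
\[
2\max\{-\xi,0\}+\min\{\Delta,\Delta^2/|\xi|\}+2T_0e^{-|\xi|/T_0}.
\]
Its integral is therefore at most $C(1+|u|+\Delta)^{3/2}$, so maximizers and near-maximizers are bounded uniformly in $\lambda$. For bounded $(u,\Delta)$ the bracket is $\cO((1+t^2)^{-1})$. The right side of \eqref{eq:PhiZ} is then $\Phi(u,\Delta)+\cO(Z^{-1})$. The formula for $p$ follows from \eqref{eq:chain} and Proposition \ref{pro:BCS}.

Put $r=u^2+\Delta^2$ and $\xi_0=t^2-\mu_0$. Then $\xi^2+\Delta^2=\xi_0^2-2\xi_0u+r$ is affine in $(u,r)$, and $F_{T_0}$ is strictly concave. So $\Phi$ is strictly concave on the convex set $\{r\ge u^2\}$. The maximizer is therefore unique, and continuous in $(\mu_0,T_0)$. Equations \eqref{eq:gap} are the stationarity conditions.

The first integral in \eqref{eq:gap} is at most $\int\min\{(2T_0)^{-1},|\xi|^{-1}\}dt\le CT_0^{-1/2}$. Hence $\Delta_*=0$ for large $T_0$. Suppose now that $T_0=0$ and $\Delta_*=0$. The derivative of $\Phi$ in $\Delta^2$ must be nonpositive, that is, $\frac\kappa4\int|\xi|^{-1}dt\le1$. This forces $\mu_0+u_*\le-(\pi\kappa/4)^2$, so $\xi>0$ for all $t$. Stationarity in $u$ then gives $u_*=0$. Thus $\Delta_*>0$ at $T_0=0$ whenever $\mu_0>-(\pi\kappa/4)^2$, and by continuity also for small $T_0$.\qed

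\subsection{Proof of Theorem \ref{thm:gorkov}}
The modes outside the shell are free and cancel in $p_g-p_0$. On the shell, $\mathcal H_g+g\rho_0^2L^d$ has the form \eqref{eq:shellH}, with $\xi=|p|^2-1+g\rho_0$ and $E=Cw$. By Theorem \ref{thm:shell} and Proposition \ref{pro:BCS}, the pressure of $\mathcal H_g$ on the shell is $\max\Phi_\fh+g\rho_0^2+\cO(w^{13/6})$.

We replace $(u,\Delta)$ by $(g\rho_0+wu,w\Delta)$. The terms containing $\rho_0$ cancel, because $\dim\fh=4\rho_0L^d$. The maximizers are bounded in the new variables, and the density of states in the shell is $\nu(1+\cO(w))$. Hence
\[
p_g-p_0=w^2\max_{u,\Delta}\Big\{\nu\int_{-1}^1\big[F_{T_0}((s-u)^2+\Delta^2)-F_{T_0}(s^2)\big]ds-\frac{u^2+\Delta^2}g\Big\}+\cO(w^{13/6}).
\]
The function in braces is concave in $(u,u^2+\Delta^2)$ and even in $u$. So the maximum is attained at $u=0$. At $T_0=0$ the stationarity condition is $\nu g\operatorname{arsinh}(1/\Delta)=1$, and the maximum is $\nu(\sqrt{1+\Delta^2}-1)=2\nu/(e^{2/\nu g}-1)$.\qed

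\section{Off-diagonal order}\label{sec:order}
In this section Assumption \ref{asu2} holds and $\fh=\operatorname{Ran}P_w$. We measure $u,v,\Delta,D,\xi,E_k,K_k$ and $\mathbb B$ in units of $\lambda^2$. We write $o(1)$ for a quantity which vanishes when first $L\to\infty$ and then $\lambda\to0$.

\subsection{Stability of the minimizer}
\begin{lemma}\label{lem:stab}
Let $\varepsilon=\varepsilon(\lambda)\to0$. Let $\Gamma$ be a quasi-free state over $\fh$ with $\langle\mathbb H_0\rangle\le C\lambda^3L^d$ and $L^{-d}\cF(\Gamma)\le-p_w^{\qf}+\varepsilon\lambda^3$. Then $\|\Delta\|_2=\Delta_*+o(1)$. If $\Delta_*>0$, then also
\begin{equation}\label{eq:grad}
\sum_q\min\{1,|q|^2/\lambda^2\}\big(|v_q|^2+|\Delta_q|^2\big)\le C\varepsilon .
\end{equation}
\end{lemma}
\begin{proof}
By Proposition \ref{pro:BCS}, $(\bar u,D)$ almost maximizes $\Phi_\fh$. By \eqref{eq:PhiZ} and uniqueness, $(\bar u,D)=(u_*,\Delta_*)+o(1)$. If $\Delta_*=0$ we are done, since $\|\Delta\|_2\le D$. Let $\Delta_*>0$. Then $K_k\ge c>0$, and both remainder terms in \eqref{eq:sos} are at most $\varepsilon\lambda^3$ in the original units. Put $t_k=(|k|-1)/\lambda$.

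\smallskip
\noindent\emph{Step 1: the fields vary slowly.} For $t_k$ above a large constant $A_0$, $K_k$ is an increasing function of $t_k$ with derivative bounded below. Consider the $k$ with $A_0\le t_k\le A_0+1$ and $q\cdot k\ge\frac12|q||k|$. There are at least $c\lambda L^d$ of them. They satisfy $K_k\le C$ and $t_{k+q}\ge t_k+|q|/2\lambda$, so $K_{k+q}-K_k\ge c\min\{1,|q|/\lambda\}$. Keeping only these $k$ in \eqref{eq:omega} and using \eqref{eq:sq}, we obtain \eqref{eq:grad}.

\smallskip
\noindent\emph{Step 2: the density is almost constant.} We show that $\|v\|_1=o(1)$. Fix a large $A$, and let $\mathcal A=\{k:A\le t_k\le2A\}$. The bound on the first remainder in \eqref{eq:sos} gives
\[
\gamma_{kk'}=\frac12\Big(1-\frac{\xi_k-\bar u}{K_k}\Big)P_k\delta_{kk'}+\frac{v_{k-k'}P_kP_{k'}}{K_k+K_{k'}}+\gamma'_{kk'},\qquad\|\gamma'\|_{\HS}^2\le C\varepsilon\lambda L^d .
\]
The density of $\one_{\mathcal A}\gamma\one_{\mathcal A}$ is nonnegative. Dividing it by $\lambda$, we find
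\begin{equation}\label{eq:pos}
0\le n_A+\sum_q\pi_A(q)v_qe^{iq\cdot x}+r(x),\qquad\pi_A(q)=\frac1{\lambda L^d}\sum_{k,\,k+q\in\mathcal A}\frac{\tr P_kP_{k+q}}{K_k+K_{k+q}} .
\end{equation}
The constant $n_A$ comes from the diagonal term. On $\mathcal A$ we have $1-(\xi_k-\bar u)/K_k\le CA^{-4}$, so $n_A\le CA^{-3}$. The function $r$ comes from $\gamma'$, and Cauchy--Schwarz in $k$ gives $\|r\|_2^2\le CA\varepsilon$.

Moreover $\pi_A(0)\ge c/A$. A shift by $q$ changes $t_k$ by at most $|q|/\lambda$, and therefore
\[
|\pi_A(q)-\pi_A(0)|\le C_A\min\{1,|q|/\lambda\}+o(1)
\]
uniformly in $q$. By \eqref{eq:grad} we may replace $\pi_A(q)$ by $\pi_A(0)$ in \eqref{eq:pos}, up to an error which is $o(1)$ in $L^2$. Hence $v\ge-CA^{-2}-r'$ with $\|r'\|_2=o(1)$. Since $v$ has mean zero, $\|v\|_1\le CA^{-2}+o(1)$. As $A$ is arbitrary, $\|v\|_1=o(1)$.

\smallskip
\noindent\emph{Step 3: uniform integrability.} We use Rumin's argument \cite{Rum}. Let $\rho_{>b}$ be the density of $\one(h>b)\gamma\one(h>b)$. By \eqref{eq:count} and the triangle inequality, $\rho_{>b}^{1/2}\ge\rho^{1/2}-Cb^{1/4}$ for $b\ge\lambda^2$. Thus
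\[
\tr h\gamma\ge\int_\Lambda\int_{\lambda^2}^\infty\rho_{>b}(x)\,db\,dx\ge c\int_\Lambda\rho^3dx-C\lambda^3L^d .
\]
Since $u=\rho/2\lambda$ in our units, this gives $\|v\|_3\le C$. Interpolating with Step 2, $\|v\|_2=o(1)$. Hence $\|\Delta\|_2^2=D^2-\|v\|_2^2=\Delta_*^2+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:order}}
Let $s=\pm\lambda^{1/88}$ and replace $\mathbb V$ by the quartic operator $\mathbb V-s\mathbb O_R$. We write $p(s)$ and $p_w^{\qf}(s)$ for the corresponding pressures, which satisfy \eqref{eq:chain}. Let $\Gamma_s$ be a quasi-free state over $\fh$ which attains $p_w^{\qf}(s)$. For an equilibrium state $\Gamma$ of the unperturbed system, the variational principle gives
\[
p(0)+s\lambda L^{-d}\langle\mathbb O_R\rangle_\Gamma\le p(s)\le p_w^{\qf}(s)+C\lambda^{3+1/44}\le p(0)+s\lambda L^{-d}\langle\mathbb O_R\rangle_{\Gamma_s}+C\lambda^{3+1/44}.
\]
We divide by $|s|\lambda^3$ and use both signs of $s$. It then suffices to show that $\lambda^{-2}L^{-d}\langle\mathbb O_R\rangle_{\Gamma_s}=\Delta_*^2+o(1)$.

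By Proposition \ref{pro:apriori} and Lemma \ref{lem:high}, both $\Gamma_s$ and a minimizer for $s=0$ satisfy $\langle\mathbb H_0\rangle\le C\lambda^3L^d$ and $|\langle\mathbb O_R\rangle|\le C\lambda^2L^d$. So Lemma \ref{lem:stab} applies to $\Gamma_s$ with $\varepsilon=C|s|$. By Wick's rule,
\[
\lambda^{-2}L^{-d}\langle\mathbb O_R\rangle_{\Gamma_s}=\sum_qe^{-R^2|q|^2/2}|\Delta_q|^2+\cO\big(\lambda^{-2}R^{-d}L^{-d}\|\gamma\|_{\HS}^2\big).
\]
The error is at most $C\lambda^{d-2}w=o(1)$, since $R\ge\lambda^{-1}$. If $\Delta_*=0$, the sum is at most $\|\Delta\|_2^2=o(1)$. If $\Delta_*>0$, then by \eqref{eq:grad} it differs from $\|\Delta\|_2^2=\Delta_*^2+o(1)$ by at most
\[
C(\lambda R)^2|s|\le C\lambda^{\frac1{88}-\frac1{100}}=o(1).
\]
This completes the proof.\qed

\appendix
\section{Two estimates for the shell}\label{app}
\begin{lemma}\label{lem:shells}
Let $\mathcal S=\{k\in(2\pi/L)\mathbb Z^d:\big||k|-1\big|\le Cw\}$. For $w$ small, $L\ge L_0(w)$ and $|q|\ge w^{2/3}$, at most $Cw^{4/3}L^d$ points $k\in\mathcal S$ satisfy $q-k\in\mathcal S$.
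\end{lemma}
\begin{proof}
After doubling the width of the shell, it is enough to bound the Lebesgue measure of the corresponding set in $\R^d$. Fix $|k|$ and let $\vartheta$ be the angle between $k$ and $q$. The condition $q-k\in\mathcal S$ confines $\cos\vartheta$ to an interval of length $Cw/|q|$ around $|q|/2$. For $d=3$ the allowed directions have measure at most $Cw/|q|$. For $d=2$ the same is true if $|q|\le1$, and the measure is at most $Cw^{1/2}$ otherwise. Integrating over $|k|$ gives $C(w^2/|q|+w^{3/2})\le Cw^{4/3}$.
\end{proof}

\begin{lemma}\label{lem:trace}
If $V$ is bounded and compactly supported, then $\|V(\cdot-x)P_w\|_{\tr}\le Cw^{1/2}$ for $\lambda\le w\le\frac12$.
\end{lemma}
\begin{proof}
Choose $\chi\in C_c^\infty(\R^d)$ with $\chi(-i\nabla)P_w=P_w$ for all such $w$. Let $\varrho(y)=(1+\operatorname{dist}(x,y))^{-2}$, and write
\[
V(\cdot-x)P_w=\big(V(\cdot-x)\chi(-i\nabla)\varrho^{-1}\big)\big(\varrho P_w\big).
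\]
The first factor has bounded Hilbert--Schmidt norm, because the kernel of $\chi(-i\nabla)$ decays rapidly. For the second, $\|\varrho P_w\|_{\HS}^2=n(w)\int_\Lambda\varrho^2\le Cw$, since $d\le3$.
\end{proof}

\end{document}
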